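# Lower Envelopes of Algebraic Surfaces in $\mathbb{R}^3$

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the lower envelope of $n$ partially defined bivariate functions of constant description complexity has combinatorial complexity $O(n\lambda_q(n))$. Here $q$ is a constant and $\lambda_q(n)$ is the maximum length of a Davenport–Schinzel sequence of order $q$ on $n$ symbols. This settles the three-dimensional case of a long-standing conjecture on envelopes, for which the best general bound, from 1994, was $O(n^{2+\varepsilon})$. The same bound holds for the overlay of two minimization diagrams and for the region between two envelopes.

The proof places a hierarchy of cells on the plane and bounds the number of cells in which a typical pair of functions appears on the envelope. For functions of $d\ge 3$ variables we do not reach the conjectured bound, but a separate argument improves $O(n^{d+\varepsilon})$ to $O(n^d\log^C n)$.

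# 1 Introduction

**Lower envelopes and their complexity.** Let $F$ be a collection of $n$ partially defined $d$-variate functions of *constant description complexity*. That is, each graph is given by a bounded number of polynomial equations and inequalities of bounded degree. The *lower envelope* $E_F$ is their pointwise minimum. Its projection to $\mathbb{R}^d$ is the *minimization diagram* $\mathcal M(F)$, and its *complexity* is the number of faces, of all dimensions, of this diagram.

For $d=1$ the complexity is $O(\lambda_q(n))$ for some constant $q$. The ratio $\lambda_q(n)/n$ is at most exponential in a power of the inverse Ackermann function $\alpha(n)$ [3, 13, 19]. It is conjectured that for every $d$ the complexity is $O(n^{d-1}\lambda_q(n))$, with $q$ depending only on $d$ and the description complexity; see [12, 21, 22].

For simplices, Pach and Sharir [18] and Edelsbrunner [9] obtained the tight bound $\Theta(n^d\alpha(n))$. Schwartz and Sharir [20] treated some special bivariate families. Halperin and Sharir [12] proved a bound of $n^2 2^{O(\sqrt{\log n})}$ for bivariate functions when every three graphs meet at most twice. Sharir [21] extended their method to the general bound $O(n^{d+\varepsilon})$, for any $\varepsilon>0$. The latter bound was proved for the overlay of two diagrams by Agarwal, Schwarzkopf and Sharir [2] for $d=2$, and by Koltun and Sharir [15] for $d=3$. Recent work such as [1] still relies on these estimates, and we know of no improvement of them.

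A related argument occurs in the work of Kaplan, Rubin and Sharir [14] on line transversals of convex polyhedra. They divide a two-dimensional parameter space into cells, and bound the number of vertices in a cell by the number of curves that actually appear there, times a Davenport–Schinzel factor. The remaining difficulty is that one curve can appear in many cells. They count these appearances by sliding along the curves, using univariate envelopes on the cell boundaries. This count is the step that puts an $\varepsilon$ in their exponent.

**Our contribution.** We give a similar reduction from vertices to appearances for general envelopes, and count the appearances in a new way. The result is the conjectured bound $O(n\lambda_q(n))$ for $d=2$ (Theorem 3.1). It extends to overlays and to regions between two envelopes (Theorem 4.1). In view of the bound for triangles, it cannot be replaced by $O(n^2)$.

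The main new ingredient is a planar substitute for the forbidden alternation in a Davenport–Schinzel sequence. Given $m$ functions and a large enough constant number of disjoint simple regions, only $O(m^{2-c})$ pairs can appear on the envelope in every one of the regions, for a constant $c>0$ (Lemma 2.2). The regions may have very different scales, so the lemma controls all levels of a hierarchy together.

We also prove the bound $O(n^d\log^C n)$ in every dimension (Theorem 4.2). Proofs not given in the main text are in the appendices.

# 2 Preliminaries

Until Theorem 4.2, all functions are bivariate. Each is continuous on a closed domain and has value $+\infty$ elsewhere. A function can *attain* an envelope only at points of its domain. Constants depend only on the description complexity.

We assume general position, which is customary and loses no generality [21, 22]. We use the following consequences.

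* The boundary of each domain, and the projection of the intersection of each two graphs, consists of $O(1)$ points and $x$-monotone arcs, called *basic arcs*. Two basic arcs meet in $O(1)$ points, and each point is incident to $O(1)$ basic arcs.
* No four graphs have a common point, and three graphs have at most $s=O(1)$ common points. At such a point the graphs are smooth and transversal. Its projection is interior to the three domains and to three basic arcs, whose tangents there are not vertical.

An *inner vertex* of $E_S$ is a point of that envelope on three graphs of $S$. We write $V(S)$ for their number, and $|\mathcal M(S)|$ for the complexity of the diagram, with edges split at the endpoints of basic arcs.

Call a quantity *tame* if it is at most $2^{C\alpha(n)^C}$ for a constant $C$. Sums and products of boundedly many tame quantities are tame. By [3], $\lambda_q(n)/n$ is tame for each fixed $q$, and every tame quantity is $O(\lambda_q(n)/n)$ for some $q$. So our goal is a bound of $n^2$ times a tame factor.

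The following facts are standard; see [22] for (a) and (b), and [6] for (c).

**Theorem 2.1.** *There is a tame $\beta\ge1$ such that (a) and (b) hold for every set $S$ of $m\le n$ functions.*

*(a) A curve of constant description complexity splits into $O(1+m\beta)$ points and arcs, on each of which the set of functions attaining $E_S$ is fixed. This number is also $O(1+m^{1.1})$.*

*(b) $|\mathcal M(S)|=O(1+V(S)+m^2\beta)$.*

*(c) For fixed $k$, the points of $\mathbb{R}^k$ have $O(m^k)$ distinct membership vectors with respect to any $m$ sets of constant description complexity.*

**Pairs that appear in many regions.** A *cell* is a point, an open subarc of a basic arc or of a vertical line, or a set
$$\{(x,y)\mid a<x<a',\ \varphi(x)<y<\varphi'(x)\},$$
where $\varphi,\varphi'$ describe basic arcs, and any of the four bounds may be infinite. A *region* is a cell or the difference of two cells. Regions have constant description complexity.

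Let $F$ and $G$ be two collections that are either equal or disjoint. A point $p\in\mathbb{R}^2$ is a *witness* for $(f,g)\in F\times G$ if $f$ attains $E_F$ and $g$ attains $E_G$ at $p$. The next lemma is proved in Appendix A.

**Lemma 2.2.** *There are constants $\kappa\ge2$ and $0<c\le1$ with the following property. Fix $\kappa$ pairwise disjoint regions and a set of $m$ functions of $F\cup G$. Then only $O(m^{2-c})$ pairs from this set have a witness in each of the regions.*

**Intervals of levels.** We also need a combinatorial lemma, proved in Appendix B. It uses the usual block structure behind inverse Ackermann bounds; compare [4, 13].

**Lemma 2.3.** *Let $J\le n$. There are $H=O(\alpha(n))$ and families $\mathcal L_1,\dots,\mathcal L_J$ with the following properties.*

*(a) $\mathcal L_b$ consists of at most $Hb$ pairwise disjoint intervals $(a,a']$ with integer endpoints and $a\ge b$.*

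*(b) Every $Y\subseteq\{1,\dots,J\}$ with $|Y|>H^\kappa$ has an element $b$ such that at least $\kappa$ intervals of $\mathcal L_b$ meet $Y$.*

# 3 The Complexity of $E_F$

**Theorem 3.1.** *Let $F$ be a collection of $n$ partially defined bivariate functions of constant description complexity. Then $E_F$ has complexity $O(n\lambda_q(n))$, where $q$ depends only on the description complexity.*

*Proof.* We build a hierarchy of cells, count the appearances of pairs in its lowest cells, and charge vertices to appearances. The first two steps will be reused for overlays, so we carry them out for collections $F,G$ that are equal or disjoint, with $|F\cup G|=n$. For the present theorem, $F=G$.

For $S\subseteq F\cup G$, let $\mathcal M(S)$ denote the overlay of $\mathcal M(S\cap F)$ and $\mathcal M(S\cap G)$. Let $w\ge1$ be any number such that
$$|\mathcal M(S)|\le w(1+|S|^2)\qquad\text{for all } S\subseteq F\cup G. \tag{1}$$

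**The hierarchy.** Put $\delta=c/(14\kappa+18)$. Choose a threshold $t\ge t_*$, where $t_*$ is a large constant, and define
$$t_i=t^{(1+\delta)^i},\qquad u_i=t_i^{\delta}=t_{i+1}/t_i .$$
Let $J$ be the least index with $t_J\ge n$. For each $i<J$, form a sample $Q_i$ by choosing every function independently with probability $p_i=u_i^{1/4}/t_i$. Put $S_i=Q_i\cup\dots\cup Q_{J-1}$ and $S_J=\emptyset$.

Over a cell $\tau$ of level $i$, each of $E_{S_i\cap F}$ and $E_{S_i\cap G}$ will be a single function or identically $+\infty$. These are the *roofs* of $\tau$. The *conflict list* $K(\tau)$ consists of the functions that are strictly below the roof of their own collection somewhere on $\tau$.

The only cell of level $J$ is the plane. For a cell $\tau$ of level $i+1$, take the vertical decomposition of the part of $\mathcal M(S_i)$ inside $\tau$. Its cells, of all dimensions, partition $\tau$. We *abandon* $\tau$ if $|Q_i\cap K(\tau)|>u_i^{3/2}$, or if one of these cells has a conflict list of size greater than $t_i$. Otherwise they become the *children* of $\tau$, and are cells of level $i$.

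A point *survives* if it lies in a cell of level $0$ and no function attaining $E_F$ or $E_G$ there belongs to $S_0$. The functions attaining these envelopes at a surviving point belong to $K(\tau)$ for every cell $\tau$ of the hierarchy that contains the point.

The next lemma is proved in Appendix C. As in Chazelle's hierarchical cuttings [7], features interior to the cells are counted globally, so that constant factors do not accumulate over the levels.

**Lemma 3.2.** *(a) A cell of level $i$ has $|K(\tau)|\le t_i$ and at most $u_i^7$ children.*

*(b) Every fixed point survives with probability at least $1/2$.*

*(c) If $t<n$, the number $N_i$ of cells of level $i$ satisfies $\mathbf E N_i\le w\,u_i^2(n/t_i)^2$.*

**Counting appearances.** An *appearance* is a triple $(f,g,\tau)$ in which $\tau$ is a cell of level $0$ containing a surviving witness for $(f,g)$. Let $I$ be the number of appearances, and put $\eta=c/2$.

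**Lemma 3.3.** *There is a tame $B$, independent of $t$ and $w$, such that*
$$\mathbf E I\le Bn^2\left(1+w\,t^{-\eta}\right). \tag{2}$$

*Proof.* If $t\ge n$, there is only one cell and $I\le n^2$. Assume $t<n$.

For a pair $(f,g)$, the cells that contain a surviving witness for it form a subtree $T_{fg}$ of the hierarchy. All its leaves have level $0$, and $I$ is the total number of leaves of these trees.

Let $\tau$ have level $b\ge1$. Write $\tau_a$ for its ancestor of level $a\ge b$, taking $\tau_b=\tau$ and $\tau_a=\mathbb{R}^2$ for $a\ge J$. The *test regions* of $\tau$ are its children and the sets $\tau_{a'}\setminus\tau_a$ for $(a,a']\in\mathcal L_b$. They are pairwise disjoint, and there are at most $u_b^7+Hb\le 2Hu_b^7$ of them.

Call a node $\tau$ of $T_{fg}$, of positive level, *exceptional* if $(f,g)$ has witnesses in at least $\kappa$ test regions of $\tau$. Apply Lemma 2.2 to $K(\tau)$ and to each choice of $\kappa$ test regions. It shows that a cell of level $b$ is exceptional for
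$$O\!\left(H^\kappa u_b^{7\kappa}\,t_b^{2-c}\right)$$
pairs.

Delete the exceptional nodes from all the trees. Each deletion creates at most $u_b^7$ new components. By Lemma 3.2(c) and the choice of $\delta$, the expected total number of components is at most
$$n^2+\sum_{b\ge1}O\!\left(H^\kappa w n^2u_b^{7\kappa+9}t_b^{-c}\right)
= n^2+O\!\left(H^\kappa w n^2t^{-\eta}\right). \tag{3}$$

Consider one component, belonging to the pair $(f,g)$. Each of its nodes has fewer than $\kappa$ children in $T_{fg}$. Take a path $\tau_0\subseteq\tau_1\subseteq\cdots$ from a node of level $0$ up to the top of the component. Let $Y$ be the set of levels at which the node on this path has at least two children in $T_{fg}$. For each $b'\in Y$, the pair has a witness in $\tau_{b'}\setminus\tau_{b'-1}$.

Suppose that $|Y|>H^\kappa$. Lemma 2.3 gives $b\in Y$ and $\kappa$ intervals $(a,a']\in\mathcal L_b$, each containing some $b'\in Y$. Since $\tau_{b'}\setminus\tau_{b'-1}\subseteq\tau_{a'}\setminus\tau_a$, the node $\tau_b$ is exceptional, a contradiction.

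Every such path therefore has at most $H^\kappa$ branching nodes, and the component has at most $\kappa^{H^\kappa}$ nodes of level $0$. Multiplying (3) by this tame quantity proves the lemma. $\square$

**Charging vertices to appearances.** From now on $F=G$. We use the index and the sliding step of [12, 21], with the slide confined to one cell; compare [14].

The *index* of a common point of three graphs is the number of their common points with larger $x$-coordinate. Let $V_j(S)$ count the inner vertices of $E_S$ of index less than $j$, and put
$$v_j=\max_{\emptyset\ne S\subseteq F}V_j(S)/|S|^2,\qquad v=v_s .$$
Then $v_0=0$. By Theorem 2.1(b), (1) holds with $w=O(v+\beta)$, and it suffices to prove that $v$ is tame.

Fix $S\subseteq F$ with $m\ge1$ elements, and build the hierarchy for $S$ in place of $F$. The same $w$ and $B$ are valid for $S$. By Lemma 3.2(b), the expected number of vertices counted by $V_{j+1}(S)$ whose projections survive is at least $V_{j+1}(S)/2$. Let $z$ be such a vertex, let $\tau$ be the cell of level $0$ containing its projection, and let $\Delta$ be the set of points over $\tau$ strictly below its roof. Then $z\in\Delta$, and every point of $\Delta$ has at most $|K(\tau)|\le t$ graphs of $S$ strictly below it.

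The three faces of the diagram at $z$ have angles smaller than $\pi$, so one of the three edges leaves $z$ to the left. Suppose it lies on the graphs of $f$ and $g$, and let $h$ be the third function. Lift the basic arc of this edge to the two graphs. Immediately to the right of $z$, the lifted arc is strictly above the graph of $h$.

Let $\gamma$ be the connected component containing $z$ of the intersection of this arc with $\Delta$. Slide to the right along $\gamma$, stopping at the first point $z'\ne z$ that lies on the graph of $h$ or over the boundary of its domain. There are three cases.

(i) *There is no such point.* Then $h$ hides the rest of $\gamma$, so $z$ is the last point of $\gamma$ on $E_S$. We charge $z$ to the appearance $(f,g,\tau)$. An appearance allows only $O(1)$ choices of $\gamma$, so there are $O(I)$ such vertices.

(ii) *The point $z'$ lies on the graph of $h$.* Then it has index less than $j$, and we charge $z$ to it. It is charged at most three times. To count these points we use the argument of Clarkson and Shor [8]. In a fresh sample that takes each function of $S$ with probability $1/t$, the point $z'$ is an inner vertex with probability at least $t^{-3}(1-1/t)^t\ge t^{-3}/4$. Hence there are at most $4t^3v_jm^2$ such points.

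(iii) *The point $z'$ lies over the boundary of the domain of $h$.* We charge $z$ to $(z',f,g,h)$, which determines it. Fix $h$ and sample the other functions as in (ii). With probability at least $t^{-2}/4$, both $f$ and $g$ attain the envelope of the sample at $z'$. By Theorem 2.1(a), applied to the boundary of the domain of $h$, there are $O(t^2m\beta)$ charges for each $h$.

Taking expectations, applying Lemma 3.3, and maximizing over $S$, we obtain
$$v_{j+1}=O\!\left(B(1+w\,t^{-\eta})+t^3(\beta+v_j)\right)\qquad\text{for every } t\ge t_*. \tag{4}$$

**Solving the recurrence.** We may assume $v\ge1$. Then (4) gives
$$v_{j+1}\le B'\left(v\,t^{-\eta}+t^3(1+v_j)\right)$$
for a tame $B'$. We claim that $v_j\le B_j\,v^{1-\theta_j}$ for $j\le s$, where $\theta_j=(\eta/6)^j$ and $B_j\ge1$ is tame. This holds for $j=0$. Given the claim for $j$, take $t=t_*v^{\theta_j/6}$. Then
$$v\,t^{-\eta}\le v^{1-\theta_{j+1}},\qquad t^3(1+v_j)=O\!\left(B_j\,v^{1-\theta_j/2}\right),$$
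which proves the claim for $j+1$.

For $j=s$ the claim reads $v\le B_s\,v^{1-\theta_s}$. Thus $v\le B_s^{1/\theta_s}$, which is tame. This proves Theorem 3.1. $\square$

# 4 Extensions

Both results below are proved in Appendix D. The first improves the $O(n^{2+\varepsilon})$ bounds of [2].

**Theorem 4.1.** *Let $F$ and $G$ be collections of partially defined bivariate functions of constant description complexity, with $n$ functions in all. Then the overlay of $\mathcal M(F)$ and $\mathcal M(G)$ has complexity $O(n\lambda_q(n))$ for some constant $q$. The same holds for the region between the lower envelope of $F$ and the upper envelope of $G$.*

The second improves the $O(n^{d+\varepsilon})$ bound of [21], and is independent of Section 3.

**Theorem 4.2.** *The lower envelope of $n$ partially defined $d$-variate functions of constant description complexity, in general position, has $O(n^d\log^C n)$ vertices. The exponent $C$ depends only on $d$ and the description complexity.*

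As in [21], the number of vertices bounds the whole complexity, up to a constant factor and an additive $O(n^d)$.

# 5 Conclusion

Envelopes of bivariate functions, and their overlays, obey a bound of Davenport–Schinzel type. Our value of $q$ is large, and we do not know its best value in terms of the description complexity.

For $d\ge3$, a polylogarithmic gap remains between Theorem 4.2 and the conjecture. The part of our argument that depends most on the plane is Lemma 3.2, which supplies nested cells of constant description complexity in nearly optimal number. Constructing such a hierarchy in higher dimensions is the natural next step.

# A Proof of Lemma 2.2

Consider any $3\kappa$ planar sets, each of which is a region or has the form $\{f<f'\}$ for two of our functions. By Theorem 2.1(c), they give $O(\kappa^2)$ membership vectors. Fix $\kappa\ge2$ so large that this number is always less than $\kappa^3$.

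Let $D_1,\dots,D_\kappa$ be the given regions. Form the bipartite graph of pairs $(f,g)$ from the given set that have a witness in every $D_a$. We show that it contains no $K_{r,r}$, for a large constant $r$. By the Kővári–Sós–Turán theorem [16], it then has $O(m^{2-1/r})$ edges.

Suppose that $f_1,\dots,f_r$ and $g_1,\dots,g_r$ span a complete bipartite graph. Choose a witness $p^a_{kl}\in D_a$ for $(f_k,g_l)$, for all $a,k,l$. If $r$ is large enough, repeated use of the product Ramsey theorem [10] gives two subsequences of length $2\kappa$, which we renumber, with the following properties.

* The outcome ($<$, $=$ or $>$) of comparing $f_i$ with $f_{i'}$ at $p^a_{kl}$ depends only on $a$ and the relative order of $i,i',k$.
* The outcome of comparing $g_i$ with $g_{i'}$ at $p^a_{kl}$ depends only on $a$ and the relative order of $i,i',l$.

If $f_i=f_k$ at $p^a_{kl}$ for some $i>k$, then all $2\kappa\ge4$ functions $f_i$ attain $E_F$ at $p^a_{1l}$. This contradicts general position. Hence $f_k<f_i$ at $p^a_{kl}$ whenever $i>k$.

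For $1\le i\le\kappa$, put $X_i=\{f_{2i-1}<f_{2i}\}$ and $Y_i=\{g_{2i-1}<g_{2i}\}$. Then $p^a_{2i-1,l}\in X_i$ and $p^a_{2i,l}\notin X_i$ for all $a$ and $l$.

Fix $a$. The statement "$p^a_{kl}\in X_i$" has the same truth value $\xi$ for all $i,k,l$ with $k<2i-1$. Choose $k(i)\in\{2i-1,2i\}$ so that the statement has the opposite value for $k=k(i)$. If $i<i'$, then $X_{i'}$ separates every point $p^a_{k(i),l}$ from every point $p^a_{k(i'),l'}$. Define $l(j)$ in the same way, using the sets $Y_j$.

The $\kappa^2$ points $p^a_{k(i),l(j)}$ therefore have distinct membership vectors with respect to the sets $X_i$ and $Y_j$. Points with different values of $a$ are separated by the disjoint regions $D_a$. We have found $\kappa^3$ membership vectors for $3\kappa$ sets, contrary to the choice of $\kappa$. $\square$

# B Proof of Lemma 2.3

Define $A_1(x)=x+1$, and let $A_{k+1}(x)$ be the result of applying $A_k$ to $x$ exactly $x+2$ times. This is a version of the Ackermann hierarchy, and $A_{k+1}(0)=A_k(A_k(0))\ge A_k(k)$. Hence the least $H$ with $A_H(0)\ge J$ is $O(\alpha(n))$.

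Build an ordered tree of intervals whose root $(0,A_H(0)]$ has rank $H$. A node $(x,A_{k+1}(x)]$ of rank $k+1$ is partitioned into $x+2$ consecutive children of rank $k$, each of the form $(y,A_k(y)]$. The leaves have rank $1$ and contain one integer each.

Let $\mathcal L_b$ consist of all right siblings of the nodes that contain $b$. These intervals are pairwise disjoint, and their left endpoints are at least $b$. A node containing $b$ has left endpoint at most $b-1$, so it has at most $b+1$ children. Thus $|\mathcal L_b|\le Hb$, proving (a).

For $b\in Y$ and $1\le k<H$, let $r_k(b)$ be the number of intervals of rank $k$ in $\mathcal L_b$ that meet $Y$. The vector $(r_1(b),\dots,r_{H-1}(b))$ determines $b$: starting at the root, its entries specify which child to enter among those that meet $Y$. If no $b$ is as required in (b), all these vectors have sum at most $\kappa-1$. There are at most $H^{\kappa-1}$ such vectors, so $|Y|\le H^\kappa$. $\square$

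# C Proof of Lemma 3.2

Throughout, $t_*$ is taken large enough to absorb constants. Let $\tau$ have level $i+1$, and write $u=u_i$. Over $\tau$, the envelopes of $S_i$ are those of the roofs of $\tau$ together with $Q_i\cap K(\tau)$. If $\tau$ is not abandoned, these are at most $\rho=u^{3/2}+2$ functions.

(a) The bound on conflict lists holds by construction. The $\rho$ functions determine $O(\rho^2)$ basic arcs, so $\tau$ has $O(\rho^4)\le u^7\le u_{i+1}^7$ children.

(b) Condition on $Q_{i+1},\dots,Q_{J-1}$. The expectation of $|Q_i\cap K(\tau)|$ is at most $p_it_{i+1}=u^{5/4}$. By Markov's inequality, it exceeds $u^{3/2}$ with probability at most $u^{-1/4}$.

The conflict list of a prospective child is a subset of $K(\tau)$ disjoint from $Q_i$. It is determined by the child and its roofs, which are described by $O(1)$ real parameters. By quantifier elimination and Theorem 2.1(c), it belongs to a family of $t_i^{O(1)}$ subsets of $K(\tau)$ that is fixed before $Q_i$ is drawn. Each subset of size greater than $t_i$ is missed by $Q_i$ with probability at most $\exp(-u^{1/4})$.

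So $\tau$ is abandoned with probability at most $2u^{-1/4}$. Summing over the levels, a fixed point fails to lie in a cell of level $0$ with probability at most $1/4$. At most six functions attain the two envelopes at the point. Each lies in $S_0$ with probability at most $\sum_ip_i\le1/24$. This proves (b).

(c) Suppose that $\tau$ is two-dimensional and not abandoned. Its number of children is at most a constant times one plus the number of vertices and edge pieces of $\mathcal M(S_i)$ in $\tau$. The cells of level $i+1$ are disjoint. Hence the vertices inside them, and the pieces incident to those vertices, number $O(|\mathcal M(S_i)|)$ in total.

Every other piece reaches the boundary of $\tau$ or goes to infinity. It therefore crosses a closed curve of constant description complexity that runs just inside the boundary, and is closed off far away if $\tau$ is unbounded. By Theorem 2.1(a), there are $O(\rho^{1.1})$ such pieces. The same theorem gives $O(\rho^{1.1})$ children when $\tau$ has lower dimension. Thus
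$$N_i\le O(|\mathcal M(S_i)|)+u^{7/4}N_{i+1}.$$

The functions belong to $S_i$ independently, each with probability at most $2p_i$, and $p_in\ge1$ for $i<J$. So (1) gives
$$\mathbf E|\mathcal M(S_i)|=O(wp_i^2n^2)=O\!\left(w\,u^{1/2}(n/t_i)^2\right).$$

We now use downward induction on $i$. The claim holds for $N_J=1$, since $n>t_{J-1}$ implies $n/t_J\ge1/u_J$. For the inductive step, use $u_{i+1}=u^{1+\delta}$, $t_{i+1}=ut_i$ and $\delta<1/16$ to get
$$\mathbf EN_i\le w\,(n/t_i)^2\left(O(u^{1/2})+u^{7/4+2\delta}\right)\le w\,u^2(n/t_i)^2. \qquad\square$$

# D Extensions

## D.1 Overlays: proof of Theorem 4.1

In general position, $F$ and $G$ are disjoint. For $S\subseteq F\cup G$ with $m$ elements, Theorem 3.1 gives a tame $B_*\ge\beta$ such that $\mathcal M(S\cap F)$ and $\mathcal M(S\cap G)$ have $O(B_*m^2)$ edges and vertices. By Theorem 2.1(a), the crossings between the two diagrams that lie on the boundary of some domain number $O(\beta m^2)$.

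At every other crossing, two functions of each collection attain its envelope. Let $X(S)$ count these crossings, and put $\chi=\max_{S\neq\emptyset}X(S)/|S|^2$. Then (1) holds with $w=O(\chi+B_*)$.

Fix $S$ and build its hierarchy with threshold $t$. In expectation, at least half of the crossings survive. Consider a surviving crossing in a cell $\tau$ of level $0$. Its four functions belong to $K(\tau)$.

An edge contained in $\tau$ carries $O(t^2)$ surviving crossings. Over all cells, such edges account for $O(t^2B_*m^2)$ crossings.

For each remaining crossing in $\tau$, both edges meet the boundary of $\tau$ in $\mathbb{R}^2$. Form a graph on $K(\tau)\cap F$ by joining two functions if they both attain $E_{S\cap F}$ at some point of this boundary. By Theorem 2.1(a), any $k$ vertices of this graph span $O(k\beta)$ edges. Repeatedly removing a vertex of minimum degree, we can orient the graph so that all out-degrees are $O(\beta)$. Do the same for $G$.

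The crossing determines one directed edge in each graph. Charge it to the appearance $(f,g,\tau)$, where $f$ and $g$ are the two tails. Each appearance is charged $O(\beta^2)$ times. Lemma 3.3 now gives
$$\chi=O\!\left(\beta^2B\left(1+(\chi+B_*)t^{-\eta}\right)+t^2B_*\right).$$
Take $t$ to be a large constant times $(\beta^2B)^{1/\eta}$. The right-hand side is then at most $\chi/2$ plus a tame quantity, so $\chi$ is tame.

For the region between two envelopes, argue as in [2]. Take the vertical decomposition of the overlay for $F$ and the negatives of the functions of $G$. Over each cell, the region is determined by at most two functions and has constant complexity. $\square$

## D.2 Higher dimensions: proof of Theorem 4.2

At each point $p\in\mathbb{R}^d$, order the functions by value. Break ties, including ties at $+\infty$, by a fixed numbering. Let $X_{fg}$ be the set of points at which $f$ precedes $g$. It has constant description complexity, and its complement is $X_{gf}$. We say that $X_{fg}$ *splits* a set if that set meets both $X_{fg}$ and $X_{gf}$.

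The following lemma identifies a function by a majority vote over a sample of constant size, a device similar to one used in sample compression [17].

**Lemma D.1.** *Let $\sigma_1,\dots,\sigma_N$ be disjoint nonempty sets, and suppose that each $X_{fg}$ splits at most $L\ge1$ of them. Then at most $4Ln+N^{r+1}$ pairs $(f,\sigma_i)$ have $f$ first at some point of $\sigma_i$, where $r$ is a constant.*

*Proof.* Choose a representative point in each $\sigma_i$. Call $f$ *heavy* if it is first somewhere in at least $4L$ of the sets. For such an $f$ and any $g\ne f$, the set $X_{fg}$ meets each of these sets and splits at most $L$ of them. So it contains at least three quarters of their representatives.

By Theorem 2.1(c), the sets $X_{fg}$ form a family of bounded VC-dimension. For such a family, every finite point set has a subset of size at most a constant $r$ that reproduces the proportion of points in each member of the family to within $1/8$ [23]. Hence there is a nonempty set $Y_f$ of at most $r$ representatives such that, for every $g\neq f$, the function $f$ precedes $g$ at more than half of the points of $Y_f$.

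Distinct heavy functions therefore have distinct sets $Y_f$. So there are at most $N^r$ heavy functions, and each contributes at most $N$ pairs. $\square$

Call a set of $d+1$ functions a *lowest set* if its members occupy the first $d+1$ places throughout some nonempty open set. The vertices of the envelope defined by at most $d$ functions number $O(n^d)$. Any other vertex is defined by $d+1$ functions, each of which passes through it or has the boundary of its graph pass below it. By transversality, these functions are all defined on an open set adjacent to the projection of the vertex, and close to that point they are lower than all the others. So they form a lowest set. Each lowest set accounts for $O(1)$ vertices.

Let $U(n)$ be the maximum number of lowest sets for at most $n$ functions. Take a collection attaining it, and choose one point from a corresponding open set for each lowest set. We choose the points so that all their coordinates are algebraically independent.

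Put $\zeta=1/(d(r+1))$ and $D=\lfloor n^\zeta\rfloor$. By the polynomial partitioning theorem [11], there is a nonzero polynomial of degree at most $D$ such that the complement of its zero set has $N=O(D^d)$ components, each containing $O(U(n)/D^d)$ of the points. By algebraic independence, fewer than $\binom{D+d}{d}=O(D^d)$ of the points lie on the zero set.

The boundary of $X_{fg}$ lies in an algebraic hypersurface of constant degree. Such a hypersurface meets $O(D^{d-1})$ of the components [5]. So Lemma D.1 applies with $L=O(D^{d-1})$ and $N^{r+1}=O(n)$.

For a component $\sigma$, let $n_\sigma$ count the functions that are among the first $d+1$ at some point of $\sigma$. Keep each function independently with probability $1/2$. A function counted by $n_\sigma$ is then kept, and is first somewhere in $\sigma$, with probability at least $2^{-d-1}$. Applying Lemma D.1 to the kept functions, we get
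$$\sum_\sigma n_\sigma=O(nD^{d-1}).$$

Thus only $O(D^d/A)$ components have $n_\sigma>An/D$. For a large constant $A$, they contain at most half of the points. The points in any other component $\sigma$ represent distinct lowest sets of its $n_\sigma$ functions, so there are at most $U(An/D)$ of them. Consequently,
$$U(n)=O\!\left(D^d\,\bigl(1+U(An/D)\bigr)\right).$$

Put $W(n)=\max_{1\le m\le n}(1+U(m))/m^d$. For large $n$, the last inequality gives $W(n)=O\!\left(W(n^{1-\zeta/2})\right)$. After $O(\log\log n)$ iterations the argument of $W$ is bounded, so $W(n)=O(\log^C n)$ for a constant $C$. $\square$
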